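\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\vr}{\varrho}
\newcommand{\vt}{\vartheta}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Cone}{\mathcal{C}^\ep}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Curl}{\operatorname{curl}}
\newcommand{\bProof}{\noindent{\bf Proof: }}
\newcommand{\eProof}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Lighthill's acoustic analogy and eighth-power law for the full
compressible Navier--Stokes system with large initial data}
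\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the sound emitted by a perfect gas in $\R^3$ at small Mach number $\ep$. The initial data are smooth and localized, of arbitrary size, and may be ill-prepared. The viscosity and the heat conductivity may vanish. On the whole lifespan of the incompressible limit, and everywhere behind the initial ac\-ous\-tic pulse, the pressure equals Lighthill's retarded integral of the incompressible flow plus an explicit echo of the pulse. The error is pointwise, and smaller than the natural size of the pressure by a factor $\ep^{1-\eta}$ for every $\eta>0$. The echo vanishes if and only if the data are well-prepared. In that case the radiated power is, to leading order, $\ep^5$ times an explicit sum of a quadrupole, a dipole and a monopole term. This proves the eighth-power law predicted by Lighthill in 1952. The proof combines a weak estimate at each spatial scale with the fact that, behind the pulse, all time derivatives of the solution are bounded uniformly in $\ep$.

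\medskip
\noindent{\bf Keywords:} Full compressible Navier--Stokes equations, Low Mach number limit, Large solutions, Acoustic analogy, Vortex sound

\medskip
\noindent{\bf Mathematics Subject Classification:} 35Q30, 35B25, 76N10, 76Q05
\end{abstract}

\tableofcontents

\section{Introduction and main results}

In dimensionless form, a perfect gas filling $\R^3$ obeys the system
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\p_t\vr+\Div(\vr u)=0,\\
&\vr(\p_tu+u\cdot\nabla u)+\frac{\nabla(\vr\theta)}{\gamma\ep^2}=\Div\mathbb S(\nabla u),\\
&\vr(\p_t\theta+u\cdot\nabla\theta)+(\gamma-1)\vr\theta\Div u
=\kappa\Delta\theta+\gamma(\gamma-1)\ep^2\,\mathbb S(\nabla u):\nabla u .
\end{aligned}\right.
\end{equation}
Here $\vr$, $u$, $\theta$ are the density, velocity and temperature, $\gamma>1$ is the adiabatic constant, and $\ep$ is the Mach number, so that sound travels at speed $1/\ep$. The stress is $\mathbb S(\nabla u)=\mu(\nabla u+\nabla u^\top)+\lambda\Div u\,\mathbb I$. The coefficients are constants, with $\kappa\ge0$ and either $\mu>0$, $\mu+\lambda\ge0$, or $\mu=\lambda=0$. Thus the Euler system is included. We write
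\[
\mathcal L=\mu\Delta+(\mu+\lambda)\nabla\Div,\qquad \nu=2\mu+\lambda,\qquad \chi=\frac\kappa\gamma,
\qquad P^\ep=\frac{\vr\theta-1}{\gamma\ep^2},
\]
and call $P^\ep$ the pressure. The initial data are $(1+\ep a_0,\,u_0,\,1+\ep\vt_0)$, where
\begin{equation}\label{data}
a_0,\ \vt_0,\ \Curl u_0,\ \Div u_0\in\mathcal S(\R^3),\qquad u_0\in L^2(\R^3),\qquad \int\Div u_0\,dx=0 .
\end{equation}
No smallness is assumed. Put $p_0=(a_0+\vt_0)/\gamma$. The data are \emph{well-prepared} if $p_0=0$ and $\Div u_0=0$. Let $\mathbb P$ and $\mathbb Q$ be the projections onto divergence-free and gradient fields. The limit system as $\ep\to0$ is
\begin{equation}\label{INS}
\left\{\begin{aligned}
&\p_tv+v\cdot\nabla v-\mu\Delta v+\nabla P=0,\qquad \Div v=0,\qquad P=\p_i\p_j(-\Delta)^{-1}(v_iv_j),\\
&\p_t\Theta+v\cdot\nabla\Theta-\chi\Delta\Theta=0,\\
&(v,\Theta)|_{t=0}=(v_0,\Theta_0):=(\mathbb Pu_0,\ p_0-a_0).
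\end{aligned}\right.
\end{equation}

Convergence to the incompressible model is well understood. It goes back to Klainerman and Majda \cite{KM} and, for ill-prepared data in the whole space, to Ukai \cite{U}. See \cite{DG,FN} for weak solutions and \cite{A,MS,JLM} for large temperature variations. The theory in critical spaces is due to Danchin \cite{D} and Danchin and He \cite{DH}, and Fujii \cite{F} obtained global solutions of the barotropic system for large critical data. Our starting point is the work of Li \cite{L} on \eqref{NS} with $\gamma=2$ and $\mu,\kappa>0$. There, for large critical data, a global regular solution of \eqref{INS} yields global solutions of \eqref{NS} for small $\ep$, which converge to it.

These theorems show that the acoustic waves disappear in the limit. They leave open how much sound the flow itself makes. Lighthill \cite{Li} answered this question formally. He rewrote the equations as a wave equation with a quadratic source, and evaluated the source on the incompressible flow. He concluded that a flow of speed $U$ and size $l$, in a gas of density $\vr_*$ and sound speed $c$, radiates a power of order $\vr_*l^2U^8c^{-5}$. In our units this is $\ep^5$. Crow \cite{C} examined the argument by formal matched expansions. Formal corrections due to temperature differences and to viscous heating are found in \cite{M} and \cite{Ka,O}.

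Lighthill's wave equation has been studied for weak solutions in \cite{FN,LN}, and radiation formulas have been derived for reduced kinetic models in \cite{BKRR}. We know of no earlier proof of the far-field formula or of the power law for the equations of gas dynamics. One obstacle is the size of the effect. The predicted wave has $L^2$ norm of order $\ep^{5/2}$. Ill-prepared data launch a pulse with $L^2$ norm of order one, and even well-prepared data launch in general a transient of order $\ep$.

We now define the fields that appear in the result. Let
\[
\mathcal Nf(t,x)=\int_{\ep|y|<t}\frac{f(t-\ep|y|,\,x-y)}{4\pi|y|}\,dy
\]
be the retarded potential for $\ep^2\p_t^2-\Delta$. \emph{Lighthill's integral} is
\begin{equation}\label{PL}
P_L^\ep=\p_i\p_j\,\mathcal N(v_iv_j)-\ep\,\p_t\Div\mathcal N(\Theta v)-\frac{\gamma-1}2\,\ep^2\p_t^2\,\mathcal N(|v|^2).
\end{equation}
At the acoustic scale $X=\ep x$ the flow looks like a point source, with moments
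\[
M(t)=\int v\otimes v\,dx,\qquad J(t)=\int\Theta v\,dx,\qquad K(t)=\frac12\int|v|^2dx .
\]
For $X\ne0$ and $t>|X|$, the potential of this source is
\begin{equation}\label{Psi}
\Psi(t,X)=\p_i\p_j\frac{\int_0^{t-|X|}M_{ij}(t')\,dt'}{4\pi|X|}-\Div\frac{J(t-|X|)-J(0)}{4\pi|X|}-(\gamma-1)\frac{K'(t-|X|)}{4\pi|X|}.
\end{equation}
The initial pulse is described by Friedlander's radiation field \cite{Fr}, damped by viscosity and heat conduction. Let $\mathcal Rf(\sigma,\om)=\int_{y\cdot\om=\sigma}f\,dS$ for $\sigma\in\R$, $\om\in S^2$, and let $\bar\nu=\frac12(\nu+(\gamma-1)\chi)$. Set
\[
\Phi(t,\sigma,\om)=-\frac1{4\pi}\exp(t\bar\nu\p_\sigma^2)\big(\p_\sigma\mathcal Rp_0+\mathcal R\Div u_0\big),\qquad
e(t,\om)=\int_\R\Phi^2\,d\sigma .
\]
Thus $e$ is the energy of the pulse per unit solid angle. The \emph{echo} is the smooth function on $\{|X|<t\}$ given by
\begin{equation}\label{echo}
\Pi(t,X)=\frac1{4\pi}\int_{S^2}\Lambda_\om\frac{e(s_*,\om)}{t-X\cdot\om}\,d\om,\qquad s_*=\frac{t^2-|X|^2}{2(t-X\cdot\om)},
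\end{equation}
where $\Lambda_\om=(\om\cdot\nabla_X)^2-(\gamma-1)\p_t\,\om\cdot\nabla_X-\frac{\gamma-1}2\p_t^2$. Finally, for $t_0>0$, the region behind the pulse is
\[
\Cone(t_0)=\{(t,x):\ \ep|x|+t_0\le t\le T-t_0\}.
\]

\begin{Theorem}\label{T1}
Assume \eqref{data}. Let $T<\infty$, and suppose that \eqref{INS} has a solution $(v,\Theta)\in C([0,T];H^m)$ for all $m$. Then, for small $\ep$, system \eqref{NS} has a unique smooth solution on $[0,T]$. For all $t_0,\eta>0$ and integers $j,k\ge0$ there are $C,\ep_0>0$ such that, for $\ep\le\ep_0$,
\begin{equation}\label{main}
\Big|\p_t^j\nabla^k\big[P^\ep-P^\ep_L-\ep^3\Pi(t,\ep x)\big]\Big|\le C\ep^{1-\eta}\jx^{-3-k}\qquad\text{in }\Cone(t_0).
\end{equation}
In the same region,
\begin{align}
\big|\p_t^j\nabla^k[P^\ep-P]\big|&\le C\ep^{1-\eta}\jx^{-2-k},\label{near}\\
\Big|\p_t^j\nabla^k\big[P^\ep-\ep^3(\p_t\Psi+\Pi)(t,\ep x)\big]\Big|&\le C\ep^{-\eta}|x|^{-4-k}\qquad\text{if }|x|\ge1.\label{far}
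\end{align}
The echo $\Pi$ vanishes identically if and only if the data are well-prepared. The constants depend on $\mu,\lambda,\kappa$ only through upper bounds for $\mu+|\lambda|+\kappa$ and $\int_0^T\|\nabla v\|_{L^\infty}dt$.
\end{Theorem}

For the second result, define the acoustic power crossing the sphere of radius $R/\ep$ by
\[
\mathcal W^\ep(t,R)=\int_{|x|=R/\ep}P^\ep\,(u-u_0)\cdot n\,dS .
\]
We subtract the steady field $u_0$, which is negligible there if $u_0\in\mathcal S$. Let $M^\circ=M-\frac23K\,\mathbb I$ be the trace-free part of $M$, and put
\begin{equation}\label{power}
\mathcal W=\frac{1}{30\pi}\big|(M^\circ)''\big|^2+\frac1{12\pi}|J''|^2+\frac{(5-3\gamma)^2}{36\pi}\,(K'')^2,
\end{equation}
where $|M^\circ|^2=\sum_{i,j}(M^\circ_{ij})^2$.

\begin{Theorem}[Eighth-power law]\label{T2}
In Theorem \ref{T1}, let the data be well-prepared. For every $\eta>0$, locally uniformly in $0<R<t<T$,
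\begin{align}
u(t,x)&=u_0(x)-\ep^4(\nabla\Psi)(t,\ep x)+O(\ep^{5-\eta})\qquad\text{for }|x|=R/\ep,\label{vel}\\
\mathcal W^\ep(t,R)&=\ep^5\big(\mathcal W+E_R'\big)(t-R)+O(\ep^{6-\eta}).\label{flux}
\end{align}
Here $E_R(\tau)=\frac12\int_{|X|>R}\big|\nabla_X[\Psi(\tau+|X|,X)]\big|^2dX$ is a polynomial in $1/R$ without constant term. If the solution of \eqref{INS} is global, then
\begin{equation}\label{law}
\lim_{R\to\infty}\ \lim_{\ep\to0}\ \ep^{-5}\,\mathcal W^\ep(\tau+R,R)=\mathcal W(\tau)\qquad\text{for all }\tau>0,
\end{equation}
and, if $v_0\neq0$,
\begin{equation}\label{lower}
\int_0^\infty\mathcal W\,d\tau\ge\frac{(5-3\gamma)^2}{81\pi}\,\frac{\big(\mu\|\nabla v_0\|_{L^2}^2\big)^3}{K(0)} .
\end{equation}
\end{Theorem}

\begin{Remark}
The natural size of the pressure in $\Cone(t_0)$ is $\jx^{-3}$. So \eqref{main} justifies Lighthill's approximation from the core of the flow out to the wave zone $|x|\approx1/\ep$. Estimates \eqref{near} and \eqref{far} are the inner and outer approximations, and their domains of validity overlap. In particular, for $t>0$ the pressure converges locally with all its derivatives, although $P^\ep$ is of size $1/\ep$ at $t=0$ when $p_0\ne0$.
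\end{Remark}

\begin{Remark}
The terms of \eqref{power} are Lighthill's quadrupole, the dipole of a heated flow \cite{M}, and the monopole of viscous heating \cite{Ka,O}. In the scaling of \cite{L} all three have the same order. By \eqref{lower}, the exponent $5$ is attained by every nonzero global viscous flow when $\gamma\ne5/3$. The total derivative $E_R'$ in \eqref{flux} accounts for energy stored in the near field.
\end{Remark}

\begin{Remark}
For ill-prepared data, Lighthill's approximation alone is wrong at leading order in the wave zone. For the Euler system, \eqref{echo} reduces to
\begin{equation}\label{echoE}
\Pi(t,X)=\frac{\gamma+1}{4\pi}\int_{S^2}\frac{e(0,\om)}{(t-X\cdot\om)^3}\,d\om ,
\end{equation}
which is positive even if $v=0$. That a pulse acts as a source along its own path is known in nonlinear acoustics \cite{W} and in the asymptotic theory of nonlinear wave equations \cite{Lin}.
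\end{Remark}

\begin{Remark}
Under the hypothesis of \cite{L} that the limit flow is global, both theorems apply for every $T$. This hypothesis holds for all $\mu\ge0$ if $v_0$ is axisymmetric without swirl \cite{UY}, which includes collisions of coaxial vortex rings. Unlike \cite{L}, we need smooth localized data, and our constants depend on $T$. We do not use the results of \cite{L}.
\end{Remark}

The proof never expands the solution to order $\ep^{5/2}$. We test the conservation laws against an advanced solution of the wave equation. Since the source is quadratic, an $L^2$ approximation with error $\ep\log(1/\ep)$ then gives \eqref{main} for averages at each scale $1\le L\lesssim1/\ep$. Averages do not exclude louder sound of short wavelength, and so they do not determine the power. To exclude such sound, we prove that
\[
|\p_t^j\nabla^k u|+\ep|\p_t^j\nabla^kP^\ep|\le C\jx^{-k}\qquad\text{in }\Cone(t_0)
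\]
for all $j$ and $k$, without any preparation of the data. Interpolation turns the averaged bounds into pointwise ones. The regularity estimate uses the scaling and rotation fields, which Sideris \cite{S} applied to the incompressible limit. It also uses the idea of Klainerman and Sideris \cite{KS} that these fields and the equations control all derivatives away from the sound cone.

Section \ref{s2} collects notation and tools, and Section \ref{s3} contains the linear estimates. In Section \ref{s4} we construct an approximate solution and derive Lighthill's identity. The a priori estimates are in Section \ref{s5}, and the theorems are proved in Section \ref{s6}. Repeated indices are summed, $\ell=\log(1/\ep)$, and $\iint$ is the integral over $(0,T)\times\R^3$. A family is called bounded if it is bounded uniformly for small $\ep$. How small may depend on the norm in question.

\section{Preliminaries}\label{s2}

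\subsection{Function classes}

Let $D=x\cdot\nabla$, $S=t\p_t+D$ and $\Omega_{ij}=x_i\p_j-x_j\p_i$. The letter $Z$ stands for any of $\p_i$, $\Omega_{ij}$, $S$. We have
\begin{equation}\label{vf}
t\p_t=S-D,\qquad |x|^2\p_i=x_iD+x_j\Omega_{ji}.
\end{equation}
Fix $t_0>0$. A family $f=f^\ep$ of smooth functions belongs to $\B_n$ if every word in the fields $Z$ and $D$ with at most $n$ letters $D$, applied to $f$, is bounded on $\Cone(t_0)$. Put $\B=\bigcap_n\B_n$.

Each $\B_n$ is stable under $Z$, under products and under composition with smooth functions. It contains $\jx^{-1}$, $x/\jx$, and $g(t,\ep x)$ for every $g$ smooth on $\{|X|<t\}$. The field $D$ commutes with $S$ and $\Omega_{ij}$, and $[\p_i,D]=\p_i$. Hence $f\in\B_{n+1}$ whenever $f,Df\in\B_n$. By \eqref{vf}, $\p_t$ and $\jx\p_i$ map $\B$ into itself. Therefore
\begin{equation}\label{symb}
f\in\B\quad\Longrightarrow\quad|\p_t^j\nabla^kf|\le C\jx^{-k}\ \text{ on }\Cone(t_0)\ \text{ for all }j,k.
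\end{equation}

For $1\le L\le(T+1)/\ep$ put
\[
|\varphi|_{L,n}=\max_{j+k\le n}L^{3+k}\|\p_t^j\nabla^k\varphi\|_{L^\infty}.
\]
A \emph{test function of scale $L$} is a function $\varphi\in C^\infty([0,\infty)\times\R^3)$ supported in $\{t\le T,\ |x|\le2L\}$ with $|\varphi|_{L,5}\le1$. It need not vanish at $t=0$.

\subsection{Analytical tools}

\begin{Lemma}\label{Llim}
On $[0,T]\times\R^3$ we have $|\p_t^j\nabla^k(v,\Theta,P)|\le C\jx^{-3-k}$ for all $j,k$. Moreover $|\nabla^ku_0|\le C\jx^{-3-k}$ and $\hat u_0\in L^\infty$.
\end{Lemma}

\bProof The classical energy estimates bound $v$ in every $H^m$ in terms of the data and $\int_0^T\|\nabla v\|_{L^\infty}dt$. So $\Curl v$ and $\Theta$ solve linear transport-diffusion equations whose coefficients are bounded with all derivatives. Weighted $L^2$ estimates keep them bounded in $\mathcal S$, and the equations give the same for their time derivatives.

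If $|\nabla^kf|\le C_k\jx^{-6-k}$ for all $k$, the Newtonian potential satisfies $|\nabla^k\Delta^{-1}f|\le C\jx^{-1-k}$. It has one more power of decay when $\int f=0$. A divergence-free Schwartz field has mean zero. So the bounds follow from $v=\Curl(-\Delta)^{-1}\Curl v$, from $\mathbb Qu_0=\nabla\Delta^{-1}\Div u_0$, and from the formula for $P$. Finally $\hat u_0$ is bounded, because the Fourier transforms of $\Curl u_0$ and $\Div u_0$ vanish at the origin.\eProof

\begin{Lemma}\label{Lpair}
Let $n\ge2$, $L\ge1$ and $|\nabla^kf|\le(L+|x|)^{-n-k}$ for $k=0,2$. Then $\big|\int fg\,dx\big|\le CL^{-n}\|\hat g\|_{L^\infty}$ for $g\in L^2$.
\end{Lemma}

\bProof Split the frequencies at $|\xi|=1/L$. This gives $\|\hat f\|_{L^1}\le CL^{-3/2}\|f\|_{L^2}+CL^{1/2}\|\nabla^2f\|_{L^2}\le CL^{-n}$.\eProof

\begin{Lemma}\label{Lint}
Let $(t_1,x_1)\in\Cone(t_0)$, $L=\langle x_1\rangle$, and $U=\Cone(t_0/2)\cap\{|x-x_1|\le L/4\}$. Let $A\ge\ep^5$. Assume that
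\begin{itemize}
\item[\rm(i)] $|\p_t^j\nabla^kf|\le C_{jk}\,\ep^{-1}L^{-k}$ on $U$ for all $j,k$;
\item[\rm(ii)] $\big|\iint f\varphi\big|\le A$ for all smooth $\varphi$ supported in $U$ with $|\varphi|_{L,6}\le1$.
\end{itemize}
Then $|\p_t^j\nabla^kf(t_1,x_1)|\le C\ep^{-\eta}AL^{-k}$ for all $j,k$ and $\eta>0$.
\end{Lemma}

\bProof Since $\ep L\le T+1$, there is $c=c(t_0,T)>0$ such that $(t_1+ct',x_1+cLx')\in U$ for $(t',x')$ in the unit ball of $\R^4$. Let $g(t',x')$ be the value of $f$ at this point. Choose $\zeta$ smooth and supported in the ball, with integral one and vanishing moments of orders $1,\dots,N-1$. Put $\zeta_h=h^{-4}\zeta(\cdot/h)$ for $0<h<1$. By Taylor's formula, (i) and (ii),
\[
|\p^\beta g(0)|\le\Big|\int g\,\p^\beta\zeta_h\Big|+C\ep^{-1}h^N\le Ch^{-10-|\beta|}A+C\ep^{-1}h^N .
\]
Take $h=\ep^{\eta/(10+|\beta|)}$, and then $N$ so large that $h^N\le\ep^6$.\eProof

\section{Linear estimates}\label{s3}

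We use the unknown $W=(p,u,s)$, where
\[
p=\frac{\log(\vr\theta)}{\gamma\ep},\qquad s=p-\frac{\log\vr}\ep,\qquad b=(\gamma-1)p+s .
\]
Then $\vr=\exp(\ep(p-s))$ and $\theta=\exp(\ep b)$. Also $W(0)=(p_0,u_0,\Theta_0)+O(\ep)$, with a remainder in $\mathcal S$. System \eqref{NS} becomes
\begin{equation}\label{W}
\mathcal M[W]W=\ep\,h(W)\,(1,0,1),\qquad h(W)=\frac\chi\vr|\nabla b|^2+\frac{\gamma-1}{\vr\theta}\,\mathbb S(\nabla u):\nabla u .
\end{equation}
Here, for $\dot W=(\dot p,\dot u,\dot s)$ and $\dot b=(\gamma-1)\dot p+\dot s$,
\[
\mathcal M[W]\dot W=(\p_t+u\cdot\nabla)\dot W+\frac1\ep\big(\Div\dot u,\ \theta\nabla\dot p,\ 0\big)-\frac1\vr\big(\chi\Delta\dot b,\ \mathcal L\dot u,\ \chi\Delta\dot b\big).
\]
We measure dissipation by
\[
\mathcal D_m(\dot W)^2=\mu\|\nabla\dot u\|_{H^m}^2+(\mu+\lambda)\|\Div\dot u\|_{H^m}^2+\chi\|\nabla\dot b\|_{H^m}^2 .
\]

\begin{Lemma}\label{Len}
Let $m\ge4$, $\ep\le1$ and $T'\le T$. Let $W$ solve \eqref{W} on $[0,T']$ with $\|W\|_{H^m}\le B$. Suppose that $\dot W\in W^{1,\infty}(0,T';H^{m+2})$ satisfies
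\[
\|\mathcal M[W]\dot W\|_{H^m}\le B\big(\|\dot W\|_{H^m}+\mathcal D_m(\dot W)\big)+g(t).
\]
Then $\sup_t\|\dot W\|_{H^m}\le C\big(\|\dot W(0)\|_{H^m}+\int_0^{T'}g\,dt\big)$, with $C$ independent of $\ep$. The same holds for a finite family of unknowns, with all norms summed over the family.
\end{Lemma}

\bProof The functions $\vr^{\pm1}$ and $\theta^{\pm1}$ are bounded. The field $\ep^{-1}\nabla\theta=\theta\nabla b$ is bounded in $H^{m-1}$. By \eqref{W}, $\p_t\theta=\ep\theta\p_tb$ is bounded in $L^\infty$.

Apply $\p^\beta$ with $|\beta|\le m$, and use $\|[\p^\beta,f_1]f_2\|_{L^2}\le C\|\nabla f_1\|_{H^{m-1}}\|f_2\|_{H^{m-1}}$. The commutators with $u$ and $\ep^{-1}\theta$ are at most $C\|\dot W\|_{H^m}$ in $L^2$. Those with $\vr^{-1}$ are at most $C\mathcal D_m(\dot W)$.

Now multiply by $(\p^\beta\dot p,\ \theta^{-1}\p^\beta\dot u,\ (\gamma-1)^{-1}\p^\beta\dot s)$ and integrate. The two terms of order $1/\ep$ cancel. The heat terms combine into $-\frac{\chi}{\gamma-1}\int\vr^{-1}\p^\beta\dot b\,\Delta\p^\beta\dot b$. After integrating by parts and summing over $\beta$, we obtain a quantity $\mathcal E\approx\|\dot W\|^2_{H^m}$ with
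\[
\mathcal E'+c\,\mathcal D_m(\dot W)^2\le C\big(\|\dot W\|_{H^m}+\mathcal D_m(\dot W)+g\big)\|\dot W\|_{H^m}.
\]
The inequalities of Young and Gronwall finish the proof.\eProof

Next we describe the pulse. Let $(q,V)$ solve
\begin{equation}\label{qV}
\p_tq+\ep^{-1}\Div V=\bar\nu\Delta q,\qquad \p_tV+\ep^{-1}\nabla q=\bar\nu\Delta V,\qquad (q,V)(0)=(p_0,\mathbb Qu_0).
\end{equation}
The field $V$ is curl-free, and $(q,V)$ is bounded in every $H^m$. For $x=r\om$ put $\Phi^\ep(t,x)=r^{-1}\Phi(t,r-t/\ep,\om)$.

\begin{Lemma}\label{Lpulse}
For every $m$ and $t\le T$,
\[
\|(q,V)\|_{W^{m,\infty}}+\|(q,V)-(1,\om)\Phi^\ep\|_{L^2}\le C\langle t/\ep\rangle^{-1}.
\]
If $\Phi(0)=0$, the data are well-prepared.
\end{Lemma}

\bProof The function $\Phi$ is smooth in $(t,\om)$ with values in $\mathcal S(\R_\sigma)$. So is its primitive in $\sigma$, because $\int\Div u_0=0$. With $d=t/\ep$ we have
\begin{equation}\label{plane}
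(q,V)(t,x)=\frac1{2\pi}\int_{S^2}(1,\om')\,\p_\sigma\Phi(t,\,x\cdot\om'-d,\,\om')\,d\om'.
\end{equation}
Indeed, the right side solves the equations in \eqref{qV}, and its vector part is curl-free and tends to zero at infinity. Use Radon's formula $f(x)=-\frac1{8\pi^2}\int_{S^2}\p_\sigma^2\mathcal Rf(x\cdot\om',\om')\,d\om'$ and the evenness of $\mathcal Rf$ in $(\sigma,\om')$. They show that at $t=0$ the scalar part is $p_0$ and the vector part has divergence $\Div u_0$. This proves \eqref{plane}, and with it the last assertion.

For $d\le1$ the estimate is clear, so let $d\ge1$. In $r\le d/2$, the $W^{m,\infty}$ and $L^2$ norms of $(q,V)$ and the $L^2$ norm of $\Phi^\ep$ are $O(d^{-N})$ for every $N$. In $r\ge d/2$, \eqref{plane} and its derivatives are at most $C\int_{-1}^1\langle rz-d\rangle^{-2}dz\le C/r$.

For the $L^2$ bound in $r\ge d/2$, let $f(\sigma,z)$ be the mean of $(1,\om')\Phi(t,\sigma,\om')$ over the circle $\om'\cdot\om=z$. It is smooth for $z\in[-1,1]$ and equals $\p_\sigma f_1$, with $f_1$ rapidly decreasing in $\sigma$. Two integrations by parts give
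\[
(q,V)=\int_{-1}^1(\p_\sigma f)(rz-d,z)\,dz
=\Big[\Big(\frac fr-\frac{\p_zf_1}{r^2}\Big)(rz-d,z)\Big]_{z=-1}^{z=1}+\frac1{r^2}\int_{-1}^1(\p_z^2f_1)(rz-d,z)\,dz .
\]
Hence $|(q,V)-(1,\om)\Phi^\ep|\le Cr^{-2}\langle r-d\rangle^{-1}+Cr^{-3}$. The $L^2$ norm of this bound over $r\ge d/2$ is $O(1/d)$.\eProof

The \emph{advanced potential} of a test function $\varphi$ is
\[
\psi(t,x)=\int\frac{\varphi(t+\ep|y|,\,x+y)}{4\pi|y|}\,dy,\qquad t\ge0.
\]
It solves $(\ep^2\p_t^2-\Delta)\psi=\varphi$ and vanishes for $t\ge T$. The advanced potential of a derivative of $\varphi$ is the same derivative of $\psi$.

\begin{Lemma}\label{Ladv}
Let $\varphi$ be a test function of scale $L$. On the support of $\psi$,
\begin{equation}\label{psi}
\ep\le C(L+|x|)^{-1},\qquad |\p_t^j\nabla^k\psi|\le C(L+|x|)^{-1-k}\quad(j+k\le5).
\end{equation}
If $\varphi$ is supported in $\Cone(t_0/2)$, then $\psi=0$ for $t+\ep|x|<t_0/2$. In this case $\iint f\psi=\iint(\mathcal Nf)\varphi$ for bounded $f$. Also, for $f\in C([0,T])$ and $\om\in S^2$,
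\begin{align}
\int_0^Tf(t)\,\psi(t,0)\,dt&=\iint\frac{f(t-\ep|x|)}{4\pi|x|}\,\varphi,\label{dual1}\\
\int_0^Tf(t)\,\psi(t,t\om/\ep)\,dt&=\iint\frac{\ep f(s_*)}{4\pi(t-X\cdot\om)}\,\varphi,\qquad X=\ep x .\label{dual2}
\end{align}
\end{Lemma}

\bProof On the support of $\psi$ we have $|x|\le2L+T/\ep$, which gives the first bound. For $|x|\le4L$, let the derivatives fall on $\varphi$. For $|x|\ge4L$, integrate in the variable $x+y$ instead. Then each $x$-derivative produces a factor $O(|x|^{-1})$ or $O(\ep)$. This proves \eqref{psi}.

If $(t+\ep|y|,x+y)\in\Cone(t_0/2)$, then $t_0/2\le t+\ep|y|-\ep|x+y|\le t+\ep|x|$. This gives the claim on the support. The three identities follow from Fubini's theorem. For \eqref{dual2}, call the variable on the left $t'$ and substitute $t=t'+|X-t'\om|$. Then $t'=s_*$ and $dt/dt'=(t-X\cdot\om)/|X-t'\om|$.\eProof

\begin{Lemma}\label{Lret}
$P_L^\ep\in\B$.
\end{Lemma}

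\bProof Let $\mathcal F$ be the class of $f$ with $|\p_t^j\nabla^kf|\le C_{jk}\jx^{-6-k}$ for all $j,k$. It is stable under $Z$ and $\p_t$, and by Lemma \ref{Llim} it contains the sources in \eqref{PL}. For $f\in\mathcal F$ the function $\mathcal Nf$ is bounded. The operator $\mathcal N$ commutes with $\p_i$ and $\Omega_{ij}$, and $S\mathcal Nf=\mathcal N(S+2)f$. So $\mathcal N\mathcal F\subset\B_0$. Next,
\[
\p_t\mathcal Nf=\mathcal N\p_tf+\frac t{4\pi\ep^2}\int_{S^2}f(0,\,x-t\om/\ep)\,d\om .
\]
In $\Cone(t_0)$ we have $|x-t\om/\ep|\ge t_0/\ep$. So the last term and all its derivatives in $(t,\ep x)$ are $O(\ep^4)$, and this term belongs to $\B$. Thus $D\mathcal Nf=\mathcal N(S+2)f-t\mathcal N\p_tf$ modulo $\B$. By induction, $\mathcal N\mathcal F\subset\B_n$ for all $n$.\eProof

\section{The approximate solution $W_a$ and the quadratic form $\mathcal Q$}\label{s4}

\begin{Definition}
With $\chi'=(\gamma-1)\chi$, the approximate solution $W_a=(p_a,u_a,s_a)$ is
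\[
p_a=q+\ep P+\ep(\bar\nu-\chi')\Div V,\qquad u_a=v+V+\ep\chi\nabla\Theta,\qquad s_a=\Theta-\ep\chi'\Div V .
\]
For a vector field $w$ and scalar functions $g,\psi$, we set
\[
\mathcal Q[w,g]\psi=w\otimes w:\nabla^2\psi-\ep\,g\,w\cdot\nabla\p_t\psi-\frac{\gamma-1}2\,\ep^2|w|^2\p_t^2\psi .
\]
\end{Definition}

\begin{Proposition}\label{Pres}
For every $m$, $W_a$ is bounded in $L^\infty(0,T;H^m)$, $\|W_a(0)-W(0)\|_{H^m}\le C\ep$, and
\[
\big\|\mathcal M[W_a]W_a-\ep h(W_a)(1,0,1)\big\|_{H^m}\le C\big(\ep+\langle t/\ep\rangle^{-1}\big).
\]
\end{Proposition}

\bProof The first two claims are immediate. In this proof $O(\ep)$ refers to the $H^m$ norm. By \eqref{qV}, $\ep\p_t\Div V=-\Delta q+O(\ep)$. Also $\chi\Delta b_a=\chi'\Delta q+\chi\Delta\Theta+O(\ep)$, $\nabla\Div V=\Delta V$ and $2\bar\nu-\chi'=\nu$. Together with \eqref{INS}, this gives
\begin{align*}
\p_tp_a+\ep^{-1}\Div u_a&=\chi\Delta b_a+O(\ep),\\
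\p_tu_a+\ep^{-1}\nabla p_a+v\cdot\nabla v&=\mathcal Lu_a+O(\ep),\\
\p_ts_a+v\cdot\nabla\Theta&=\chi\Delta b_a+O(\ep).
\end{align*}
Replacing $\vr_a^{-1}$ by $1$ and dropping $\ep h(W_a)$ costs $O(\ep)$. The remaining terms are
\[
u_a\cdot\nabla p_a,\qquad u_a\cdot\nabla u_a-v\cdot\nabla v,\qquad u_a\cdot\nabla s_a-v\cdot\nabla\Theta,\qquad \ep^{-1}(\theta_a-1)\nabla p_a .
\]
Up to $O(\ep)$, each is a sum of products of a function bounded in $H^m$ with $V$, $\nabla V$ or $\nabla q$. We conclude by Lemma \ref{Lpulse}.\eProof

For a solution of \eqref{NS} put $a=(\vr-1)/\ep$, $\vt=(\theta-1)/\ep$, and
\[
\bm=\vr u,\qquad \mathfrak k=\tfrac12\vr|u|^2,\qquad \mathfrak e=\ep\big(P^\ep+(\gamma-1)\mathfrak k\big),\qquad
\mathfrak j=\vt\bm+(\gamma-1)\ep\big(\mathfrak ku-\mathbb S(\nabla u)u\big).
\]
The conservation of mass, momentum and total energy reads
\begin{equation}\label{cons}
\left\{\begin{aligned}
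&\p_ta+\ep^{-1}\Div\bm=0,\\
&\p_t\bm+\nabla P^\ep+\Div(\bm\otimes u)=\mathcal Lu,\\
&\p_t\mathfrak e+\ep^{-1}\Div\bm+\Div\mathfrak j=\chi\Delta\vt .
\end{aligned}\right.
\end{equation}
The next statement is Lighthill's identity \cite{Li}, in weak form and with the energy equation in place of the mass equation.

\begin{Proposition}\label{Pid}
Let $\varphi$ be a test function with advanced potential $\psi$. Then
\[
\iint P^\ep\varphi=\iint\Big(\bm\otimes u:\nabla^2\psi-\ep\,\mathfrak j\cdot\nabla\p_t\psi-(\gamma-1)\ep^2\,\mathfrak k\,\p_t^2\psi\Big)+I_0(\psi)-\ep I_1(\psi),
\]
where
\begin{align*}
I_0(\psi)&=\int\big(\bm\cdot\nabla\psi-\ep\,\mathfrak e\,\p_t\psi\big)\big|_{t=0}\,dx,\\
I_1(\psi)&=\iint\big((\nu a+\chi\vt)\,\p_t\Delta\psi+\nu\,au\cdot\nabla\Delta\psi\big)+\nu\int a_0\,\Delta\psi(0)\,dx .
\end{align*}
\end{Proposition}

\bProof Multiply the second equation of \eqref{cons} by $\nabla\psi$ and the third by $-\ep\p_t\psi$. Add and integrate by parts. The terms $\iint\bm\cdot\nabla\p_t\psi$ cancel, and $P^\ep$ is multiplied by $(\ep^2\p_t^2-\Delta)\psi=\varphi$. The viscous term is $\nu\iint u\cdot\nabla\Delta\psi$. In it, substitute $u=\bm-\ep au$ and use $\Div\bm=-\ep\p_ta$.\eProof

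\section{A priori estimates}\label{s5}

For fixed $\ep$, system \eqref{NS} is a symmetric hyperbolic or hyperbolic-parabolic system. By the local theory \cite{Kaw,VH}, it has a unique maximal solution with $W$ smooth in time with values in every $H^m$. This solution continues as long as $\|W\|_{H^4}$ stays bounded.

\begin{Lemma}\label{Lapp}
For small $\ep$ the solution exists on $[0,T]$, and $\sup_{t\le T}\|W-W_a\|_{H^m}\le C\ep\ell$ for every $m$.
\end{Lemma}

\bProof Let $m\ge4$ and $\dot W=W-W_a$. Consider a time interval on which $\|\dot W\|_{H^m}\le1$. Up to the residual of Proposition \ref{Pres},
\[
\mathcal M[W]\dot W=(\mathcal M[W_a]-\mathcal M[W])W_a+\ep\big(h(W)-h(W_a)\big)(1,0,1).
\]
The first term on the right is at most $C\|\dot W\|_{H^m}$ in $H^m$, because $W_a$ is bounded in $H^{m+2}$ and $\ep^{-1}\|\theta-\theta_a\|_{H^m}\le C\|\dot W\|_{H^m}$. The second is at most $C(\|\dot W\|_{H^m}+\mathcal D_m(\dot W))$. This follows from the product estimate $\|f_1f_2\|_{H^m}\le C(\|f_1\|_{L^\infty}\|f_2\|_{H^m}+\|f_1\|_{H^m}\|f_2\|_{L^\infty})$ and from $|\lambda|\le\mu+(\mu+\lambda)$. Lemma \ref{Len} gives
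\[
\|\dot W\|_{H^m}\le C\ep+C\int_0^T\langle t/\ep\rangle^{-1}dt\le C\ep\ell .
\]
For small $\ep$ this is less than $1/2$, and a continuity argument concludes.\eProof

\begin{Lemma}\label{Lvf}
For every word $Z^\alpha$ and every $m$, $Z^\alpha W$ is bounded in $L^\infty(0,T;H^m)$.
\end{Lemma}

\bProof For fixed $\ep$ these norms are finite. Indeed, $\jx^n\nabla^nW\in L^\infty(0,T;H^m)$ for all $m$, by induction on $n$. To see this, differentiate \eqref{W} $n$ times and multiply by $\jx^n\langle\delta x\rangle^{-n}$. Apply Lemma \ref{Len} with a constant $B$ that depends on $\ep$ and the coefficients but not on $\delta$, and let $\delta\to0$. The equations give the same conclusion for all time derivatives of $W$.

For the uniform bound it suffices to treat words $\Gamma^\alpha$ in $S$ and the rotations. In this proof, let the rotations act on $u$ as Lie derivatives. This changes $\Gamma^\alpha W$ only by words of lower order. At $t=0$ the field $S$ acts as $D$, so $\Gamma^\alpha W(0)$ is bounded in every $H^m$ by Lemma \ref{Llim}. We argue by induction on $|\alpha|$, for all $m$ at once. The case $\alpha=0$ is Lemma \ref{Lapp}.

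System \eqref{W} is invariant under rotations. For $\p\in\{\p_t,\p_i\}$ we have $(S+1)\p=\p S$, and $(S+1)\nabla^2=\nabla^2(S-1)$. Apply $\Gamma^\alpha$ to \eqref{W}, with $S$ replaced by $S+1$. No time derivative and no term of order $1/\ep$ is left over, since $\ep^{-1}\Gamma\theta=\theta\Gamma b$. So $\mathcal M[W]\Gamma^\alpha W$ is a finite sum of terms of three kinds.
\begin{itemize}
\item Terms that involve only $\Gamma^\beta W$ with $|\beta|<|\alpha|$ and their space derivatives. They are bounded in $H^m$ by the induction hypothesis.
\item Terms in which the undifferentiated $\Gamma^\alpha W$ is multiplied by a smooth function of $(\ep,W,\nabla W,\nabla^2W)$. They are at most $C\|\Gamma^\alpha W\|_{H^m}$.
\item The terms $2\ep\chi\vr^{-1}\nabla b\cdot\nabla\Gamma^\alpha b$ and $2\ep(\gamma-1)(\vr\theta)^{-1}\mathbb S(\nabla\Gamma^\alpha u):\nabla u$. They are at most $C\mathcal D_m(\Gamma^\alpha W)$.
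\end{itemize}
Lemma \ref{Len} completes the induction.\eProof

The next lemma excludes fast oscillations behind the pulse.

\begin{Lemma}\label{Lslow}
For every $t_0>0$ we have $W\in\B$. Hence $a$, $u$, $\vt$ and $\ep P^\ep$ belong to $\B$.
\end{Lemma}

\bProof By Lemma \ref{Lvf} and Sobolev's inequality, $W\in\B_0$. Assume that $W\in\B_n$. Put $\phi=p/\ep$ and write \eqref{W} as
\[
\p_tp+\ep^{-1}\Div u=F_1,\qquad \p_tu+\nabla\phi=F_2,\qquad \p_ts=F_3 .
\]
The $F_i$ are smooth functions of $(\ep,W,\nabla W,\nabla^2W)$, up to $\ep=0$. So they belong to $\B_n$. Replacing $t\p_t$ by $S-D$, we get
\begin{equation}\label{ell}
t\Div u=\ep^2D\phi+\ep(tF_1-Sp),\qquad t\nabla\phi=Du+tF_2-Su,\qquad Ds=Ss-tF_3 .
\end{equation}
We claim that $\nabla\phi\in\B_n$. Granting this, $Du$ and $Ds$ lie in $\B_n$ by \eqref{ell}, and so does $Dp=\ep x\cdot\nabla\phi$. Thus $W\in\B_{n+1}$, and the lemma follows by induction.

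\emph{The radial derivative.} By \eqref{vf}, $x\cdot Du=|x|^2\Div u-x_j\Omega_{ji}u_i$. Take the scalar product of the second identity in \eqref{ell} with $tx$, and insert the first. This gives
\[
(t^2-\ep^2|x|^2)\,D\phi=x\cdot\big[\ep x\,(tF_1-Sp)+t\,(tF_2-Su)\big]-t\,x_j\Omega_{ji}u_i .
\]
Both $\ep x$ and $(t^2-\ep^2|x|^2)^{-1}$ belong to $\B$. Therefore $D\phi=x\cdot G$ with $G\in\B_n$.

\emph{The angular derivatives.} Applying $\Omega_{ji}$, we get $D\Omega_{ji}\phi=x\cdot G^{ji}$ with $G^{ji}\in\B_n$. Since $\Omega_{ji}\phi$ vanishes at $x=0$,
\[
\Omega_{ji}\phi(t,x)=x\cdot\int_0^1G^{ji}(t,zx)\,dz .
\]
The integral belongs to $\B_n$. Indeed, the time slices of $\Cone(t_0)$ are balls centered at the origin, and the map $x\mapsto zx$ commutes with $D$, $S$, $\Omega_{ij}$, and with $\p_i$ up to a factor $z$.

\emph{Conclusion.} By \eqref{vf}, each component of $|x|^2\nabla\phi$ is now a sum of terms $x_jx_kf$ with $f\in\B_n$. By the second identity in \eqref{ell}, each component of $\nabla\phi$ is also a sum of terms $f$ and $x_jf$ with $f\in\B_n$. Add the two expressions and divide by $\jx^2$. This proves the claim.\eProof

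The linear terms in Proposition \ref{Pid} are handled by the following substitute for an $L^1$ bound.

\begin{Lemma}\label{Lfour}
The Fourier transforms of $a$, $u$, $\vt$ are bounded in $L^\infty((0,T)\times\R^3)$.
\end{Lemma}

\bProof Put $\mathfrak s=\mathfrak e-a$ and $\mathfrak b=(\gamma-1)\mathfrak e+\mathfrak s$. Then
\[
u=\bm-\ep au,\qquad \vt=\mathfrak b-\ep a\vt-\gamma(\gamma-1)\ep\mathfrak k,\qquad P^\ep=\ep^{-1}\mathfrak e-(\gamma-1)\mathfrak k .
\]
So \eqref{cons} becomes
\[
\p_t\mathfrak e+\ep^{-1}\Div\bm-\chi\Delta\mathfrak b=f_1,\qquad
\p_t\bm+\ep^{-1}\nabla\mathfrak e-\mathcal L\bm=f_2,\qquad
\p_t\mathfrak s-\chi\Delta\mathfrak b=f_1 .
\]
Here $f_1,f_2$ are sums of derivatives of terms at least quadratic in $(a,u,\vt,\nabla u)$, with bounded coefficients. By Lemma \ref{Lapp} they are bounded in $L^\infty(0,T;L^1)$.

For each $\xi$ consider $N^2=|\hat{\mathfrak e}|^2+|\hat\bm|^2+(\gamma-1)^{-1}|\hat{\mathfrak s}|^2$. In $\p_tN^2$ the terms of order $1/\ep$ cancel, and the dissipative terms are nonpositive. Hence $\p_tN^2\le CN$. At $t=0$, $N$ is bounded by Lemma \ref{Llim}. So $N$ is bounded, and the relations above give the claim.\eProof

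We can now evaluate the right side of Lighthill's identity. Write
\[
\Lambda^\ep_\om=(\om\cdot\nabla)^2-(\gamma-1)\ep\p_t\,\om\cdot\nabla-\tfrac{\gamma-1}2\ep^2\p_t^2 ,
\]
where $\om$ is treated as a constant. This is $\ep^2\Lambda_\om$ in the variable $X=\ep x$.

\begin{Lemma}\label{Lweak}
For every test function $\varphi$ of scale $L$,
\begin{equation}\label{weak}
\iint P^\ep\varphi=\iint\mathcal Q[v,\Theta]\psi+\int_0^T\!\!\int_{S^2}e(t,\om)\,(\Lambda_\om^\ep\psi)(t,t\om/\ep)\,d\om\,dt+I_0(\psi)+O(\ep\ell L^{-3}).
\end{equation}
Moreover,
\begin{equation}\label{point}
\int\mathcal Q[v,\Theta]\psi\,dx=\big(M:\nabla^2\psi-\ep J\cdot\nabla\p_t\psi-(\gamma-1)\ep^2K\p_t^2\psi\big)(t,0)+O(L^{-4}).
\end{equation}
\end{Lemma}

\bProof By \eqref{psi},
\begin{equation}\label{kern}
\big|\nabla^k\big(\nabla^2\psi,\ \ep\nabla\p_t\psi,\ \ep^2\p_t^2\psi\big)\big|\le C(L+|x|)^{-3-k},\qquad k=0,1 .
\end{equation}
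Since $\jx(|v|^2+|\Theta|^2)$ is integrable, \eqref{point} follows from the mean value theorem.

For \eqref{weak}, start from Proposition \ref{Pid}. By \eqref{psi} and Lemmas \ref{Lpair} and \ref{Lfour}, the term $\iint(\nu a+\chi\vt)\p_t\Delta\psi$ is $O(L^{-3})$. The other terms of $I_1$ are $O(L^{-3})$ because $au$ and $a_0$ are bounded in $L^1$. Next, $\bm\otimes u$, $\mathfrak j$, $\mathfrak k$ differ from $u\otimes u$, $\vt u$, $\frac12|u|^2$ by $O(\ep)$ in $L^1$. Hence
\[
\iint P^\ep\varphi=\iint\mathcal Q[u,\vt]\psi+I_0(\psi)+O(\ep L^{-3}).
\]
By Lemmas \ref{Lapp} and \ref{Lpulse},
\[
\|u-v-\om\Phi^\ep\|_{L^2}+\|\vt-\Theta-(\gamma-1)\Phi^\ep\|_{L^2}\le C\big(\ep\ell+\langle t/\ep\rangle^{-1}\big).
\]
By Lemma \ref{Llim}, $\int(|v|+|\Theta|)|\Phi^\ep|\,dx\le C\langle t/\ep\rangle^{-2}$. The time integrals of both bounds are $O(\ep\ell)$. So \eqref{kern} gives
\[
\iint\mathcal Q[u,\vt]\psi=\iint\mathcal Q[v,\Theta]\psi+\int_0^T\!\!\int_{S^2}\!\int_0^\infty\Phi(t,r-d,\om)^2\,(\Lambda^\ep_\om\psi)(t,r\om)\,dr\,d\om\,dt+O(\ep\ell L^{-3}),
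\]
where $d=t/\ep$. By \eqref{kern} again,
\[
|(\Lambda^\ep_\om\psi)(t,r\om)-(\Lambda^\ep_\om\psi)(t,d\om)|\le C\langle r-d\rangle^5(L+d)^{-4}.
\]
Also $\int_0^\infty\Phi(t,r-d,\om)^2dr=e(t,\om)+O(\langle d\rangle^{-2})$. Since $\Phi$ decreases rapidly in $\sigma$, the two errors contribute at most
\[
C\int_0^T\big((L+t/\ep)^{-4}+L^{-3}\langle t/\ep\rangle^{-2}\big)\,dt\le C\ep L^{-3}.
\]
This proves \eqref{weak}.\eProof

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{s6}

Fix $(t_1,x_1)\in\Cone(t_0)$, and let $L=\langle x_1\rangle$ and $U$ be as in Lemma \ref{Lint}. On $U$ we have $\jx\approx L$, and $|x|\ge L/3$ if $|x_1|\ge1$. Let $\varphi$ be supported in $U$ with $|\varphi|_{L,6}\le1$. It is a test function of scale $L$. Recall that $\ep L\le T+1$.

\medskip
\noindent{\bf Proof of Theorem \ref{T1}.} Existence is part of Lemma \ref{Lapp}.

\emph{Step 1: averaged estimates.} We identify the terms of \eqref{weak} by applying Lemma \ref{Ladv} to $\varphi$ and its derivatives. The first term equals $\iint P_L^\ep\varphi$. By \eqref{dual2}, the second equals $\iint\ep^3\Pi(t,\ep x)\varphi$. In the third, $\psi$ and $\p_t\psi$ vanish at $t=0$ for $\ep|x|<t_0/2$. The functions $\Div\bm(0)$ and $\ep P^\ep(0)$ are bounded in $\mathcal S$, and $\mathfrak k(0)\le C\jx^{-6}$. Hence $I_0(\psi)=O(\ep^6)$, and
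\begin{equation}\label{w1}
\Big|\iint\big(P^\ep-P^\ep_L-\ep^3\Pi(t,\ep x)\big)\varphi\Big|\le C\ep\ell L^{-3}.
\end{equation}

For the inner approximation, $-\Delta P=\p_i\p_j(v_iv_j)$ gives
\[
\iint v\otimes v:\nabla^2\psi=\iint P\varphi-\ep^2\iint P\,\p_t^2\psi .
\]
Here $|\hat P|\le C\|v\|^2_{L^2}$. By \eqref{psi}, Lemma \ref{Lpair} applies to $\ep\p_t^2\psi$ with $n=2$, so the last term is $O(\ep L^{-2})$. The other two terms of $\iint\mathcal Q[v,\Theta]\psi$ are $O(\ep L^{-2})$ by \eqref{psi}. So is the contribution of the echo, since $\ep^3\le C\ep L^{-2}$. Thus
\begin{equation}\label{w2}
\Big|\iint(P^\ep-P)\varphi\Big|\le C\ep\ell L^{-2}.
\end{equation}

For the outer approximation let $|x_1|\ge1$. By \eqref{point} and \eqref{dual1},
\[
\iint\mathcal Q[v,\Theta]\psi=\iint\ep^3(\p_t\Psi)(t,\ep x)\,\varphi+O(L^{-4}).
\]
Therefore
\begin{equation}\label{w3}
\Big|\iint\big(P^\ep-\ep^3(\p_t\Psi+\Pi)(t,\ep x)\big)\varphi\Big|\le C\ell L^{-4}.
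\end{equation}

\emph{Step 2: pointwise estimates.} Each function in \eqref{w1}--\eqref{w3} satisfies condition (i) of Lemma \ref{Lint}. For $P^\ep$ and $P_L^\ep$ this follows from Lemmas \ref{Lslow} and \ref{Lret} and from \eqref{symb}, all with $t_0/2$ in place of $t_0$. For $P$ it follows from Lemma \ref{Llim}. For the other two, $\Pi$ is smooth in the open cone, and $|\p_t^j\nabla_X^k\Psi|\le C|X|^{-3-k}$ for $t_0/2+|X|\le t\le T$. Lemma \ref{Lint} now gives \eqref{main}, \eqref{near} and \eqref{far}, the factor $\ell$ being absorbed in $\ep^{-\eta}$. In all these estimates the coefficients enter only through their upper bounds and through Lemma \ref{Llim}. This gives the stated uniformity.

\emph{Step 3: the echo.} For well-prepared data $\Phi=0$, so $\Pi=0$. On functions of $t-X\cdot\om$, the operator $\Lambda_\om$ acts as $\frac{\gamma+1}2\p_t^2$. This gives \eqref{echoE} when $e$ does not depend on time. In general $e$ is smooth up to $t=0$, and $s_*$ is homogeneous of degree one in $(t,X)$. At $X=0$, the terms of \eqref{echo} in which a derivative falls on $e$ are therefore $O(t^{-2})$. Hence
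\[
\lim_{t\to0}t^3\,\Pi(t,0)=\frac{\gamma+1}{4\pi}\int_{S^2}e(0,\om)\,d\om .
\]
By Lemma \ref{Lpulse}, this is positive unless the data are well-prepared.\eProof

\noindent{\bf Proof of Theorem \ref{T2}.} Now $\Phi=q=0$, $V=0$, $u_0=v_0$ and $\bm(0)=v_0-\ep\Theta_0v_0$. We take $\ep|x_1|=R$, so that $L\approx1/\ep$.

\emph{Step 1: the velocity.} By Lemmas \ref{Llim} and \ref{Lapp},
\begin{equation}\label{tail}
\|u(t)\|_{L^2(|x|\ge L/3)}\le C\ep\ell\qquad(0\le t\le T).
\end{equation}
Put $\varphi^\flat=\int_t^\infty\varphi\,dt'$ and $\psi^\flat=\int_t^\infty\psi\,dt'$. The momentum equation gives
\[
\iint(\bm_i-\bm_i(0))\,\varphi=\iint P^\ep\p_i\varphi^\flat+\iint\bm_i\,u\cdot\nabla\varphi^\flat+\iint(\mathcal Lu)_i\,\varphi^\flat .
\]
The second term on the right is $O(\ep^6\ell^2)$ by \eqref{tail}. The third is $O(\ep^5)$ by Lemmas \ref{Lpair} and \ref{Lfour}, after moving $\mathcal L$ onto $\varphi^\flat$. On the left we may replace $\bm$ by $u=\bm-\ep au$, at a cost $O(\ep^5\ell)$ by \eqref{tail}.

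Up to a constant factor, $L\p_i\varphi^\flat$ is a test function of scale $L$, with advanced potential $L\p_i\psi^\flat$. So Lemma \ref{Lweak} applies to the first term on the right. In $I_0(\p_i\psi^\flat)$, the part containing $\p_t\p_i\psi^\flat=-\p_i\psi$ is $O(\ep^6)$, as in the previous proof. Since $\Div v_0=0$, the other part equals
\[
-\ep\int\Theta_0v_0\cdot\nabla\p_i\psi^\flat(0)\,dx=-\ep\int_0^TJ(0)\cdot\nabla\p_i\psi(t,0)\,dt+O(\ep^5).
\]
Combine this with \eqref{weak} and \eqref{point}, and integrate the term containing $M$ by parts in time. We obtain
\[
\iint P^\ep\p_i\varphi^\flat=\int_0^T\Big[\Big(\int_0^tM\Big):\nabla^2+\ep\,(J-J(0))\cdot\nabla+(\gamma-1)\ep^2K\p_t\Big]\p_i\psi\,(t,0)\,dt+O(\ep^5\ell).
\]
By \eqref{dual1} and \eqref{Psi}, the integral on the right is $\iint\ep^3\Psi(t,\ep x)\,\p_i\varphi$. Therefore
\[
\Big|\iint\big(u-u_0+\ep^4(\nabla\Psi)(t,\ep x)\big)\varphi\Big|\le C\ep^5\ell .
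\]
Lemmas \ref{Lslow} and \ref{Lint} give \eqref{vel}.

\emph{Step 2: the power.} On the sphere $|x|=R/\ep$, \eqref{far} reads $P^\ep=\ep^3\p_t\Psi+O(\ep^{4-\eta})$. Together with \eqref{vel}, this gives
\[
\mathcal W^\ep(t,R)=\ep^5F(t-R,R)+O(\ep^{6-\eta}),\qquad F(\tau,R)=-R^2\int_{S^2}(\p_t\Psi\,\p_r\Psi)(\tau+R,R\om)\,d\om .
\]
The function $\Psi$ is defined, and solves $(\p_t^2-\Delta_X)\Psi=0$, for all $X=r\om\ne0$ with $0<t-r<T$. It has the form $\sum_{n=1}^3r^{-n}\Psi_n(t-r,\om)$, where
\[
4\pi\,\p_\tau\Psi_1=\om\cdot(M^\circ)''\om+\om\cdot J''+\big(\tfrac53-\gamma\big)K''.
\]
The three terms are spherical harmonics of different degrees. For a symmetric trace-free matrix $A$ and a vector $y$,
\[
\int_{S^2}(\om\cdot A\om)^2d\om=\frac{8\pi}{15}|A|^2,\qquad \int_{S^2}(\om\cdot y)^2d\om=\frac{4\pi}3|y|^2 .
\]
Hence $F(\tau,\infty)=\int_{S^2}(\p_\tau\Psi_1)^2d\om=\mathcal W(\tau)$. In the variables $(\tau,R)$, the energy identity for the wave equation is
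\[
\p_RF=-\p_\tau\Big(\frac{R^2}2\int_{S^2}|\nabla\Psi+\om\,\p_t\Psi|^2(\tau+R,R\om)\,d\om\Big).
\]
Integrating from $R$ to infinity, we get $F=\mathcal W+E_R'$. The form of $\Psi$ shows that $E_R$ is a polynomial in $1/R$ without constant term. This proves \eqref{flux}. If $v$ is global, we may choose $T>\tau+R$ for every $R$, and \eqref{law} follows.

\emph{Step 3: the lower bound.} Let $\delta=-K'(0)=\mu\|\nabla v_0\|_{L^2}^2$. We may assume that $\delta>0$. By Taylor's formula and the Cauchy--Schwarz inequality,
\[
0\le K(t)\le K(0)-\delta t+3^{-1/2}\,t^{3/2}\,\|K''\|_{L^2(0,\infty)} .
\]
The choice $t=3K(0)/\delta$ gives $\|K''\|_{L^2(0,\infty)}^2\ge\frac49\,\delta^3/K(0)$. With \eqref{power}, this is \eqref{lower}.\eProof

\end{document}
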